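\documentclass[12pt]{amsart}
\usepackage{amssymb,amsmath}
\numberwithin{equation}{section}
\newtheorem{thm}{Theorem}[section]
\newtheorem{lemma}[thm]{Lemma}
\newtheorem{prop}[thm]{Proposition}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\R}{\mathbb R}
\newcommand{\C}{\mathbb C}
\newcommand{\Sp}{\mathbb S}
\newcommand{\mco}{\mathcal O}
\newcommand{\mce}{\mathcal E}
\newcommand{\mcn}{\mathcal N}
\newcommand{\bn}{\mathbf n}
\newcommand{\bT}{\mathbf T}
\newcommand{\osc}{\operatorname{osc}}
\newcommand{\cost}{\operatorname{cost}}

\title[Failure of Weyl asymptotics]{Failure of Weyl asymptotics for the resonances of a convex Robin obstacle}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}

\begin{abstract}
This paper shows that the resonance counting function in obstacle scattering need not have Weyl asymptotics. In every dimension $d\geq2$ there is a real analytic Robin condition on the exterior of an ellipsoid for which the number of resonances of norm less than $r$, divided by $r^d$, has no limit. In even dimensions this happens on every nonphysical sheet. For sufficiently elongated ellipsoids of revolution it is the behavior of a Baire generic Robin coefficient. The proof compares the scattering determinant with the singular values of an explicit operator, using small perturbations for a lower bound and a complex deformation of the boundary for an upper bound.
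\end{abstract}

\maketitle

\section{Introduction}

We prove that the bounds of order $r^d$ for the number of resonances of an obstacle in $\R^d$ cannot in general be improved to an asymptotic formula. The examples are self-adjoint, strictly convex and real analytic, and they exist in every dimension $d\geq2$.

Let $\mco\subset\R^d$ be a smooth bounded open set with connected complement, and let $\nu$ be the unit normal pointing out of $\mco$. For $\gamma\in C^\infty(\partial\mco;\R)$, let $P_\gamma$ be $-\Delta$ on $\R^d\setminus\overline\mco$ with the Robin condition $\partial_\nu v=\gamma v$. The cut-off resolvent $\chi(P_\gamma-\lambda^2)^{-1}\chi$ continues meromorphically from the upper half plane $\C_+$ to $\C$ when $d$ is odd, and to the logarithmic cover of $\C\setminus\{0\}$ when $d$ is even. Its poles, counted with multiplicity, are the resonances $\lambda_j$. For even $d$ and $k\geq1$ set
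\[
n_k^\gamma(r)=\#\{\lambda_j:\ |\lambda_j|<r,\ k\pi<\arg\lambda_j<(k+1)\pi\}.
\]
By symmetry, the sheet with index $-k$ has the same counting function. For odd $d$ we allow only $k=1$, and $n_1^\gamma(r)$ counts all resonances with $|\lambda_j|<r$.

Christiansen \cite{ch-sharp} proved that in even dimensions
\begin{equation}\label{eq:twosided}
r^d/C\leq n_1^\gamma(r)\leq Cr^d,\qquad r\gg1,
\end{equation}
for every nonempty obstacle and every $\gamma$. The upper bound is Vodev's \cite{vodev1,vodev2}, and its odd-dimensional counterpart goes back to Melrose \cite{melrose}. The analogy with eigenvalues suggests that $r^{-d}n_k^\gamma(r)$ should converge. We show that it need not. Write $x=(x_1,x')$ and
\[
\mco_b=\{x\in\R^d:\ x_1^2+b^{-2}|x'|^2<1\}.
\]

\begin{thm}\label{thm:main}
Let $d\geq2$. There is a $b_0>0$ such that for $0<b<b_0$ there is a positive real analytic function $\gamma$ on $\partial\mco_b$ with
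\[
\liminf_{r\to\infty}\frac{n_k^\gamma(r)}{r^d}<\limsup_{r\to\infty}\frac{n_k^\gamma(r)}{r^d}\qquad\text{for every }k.
\]
\end{thm}

Weyl asymptotics for the full counting function are known for potentials in dimension one \cite{zw-line}, and in odd dimensions for balls and a class of radial potentials \cite{stefanov,zw-radial}. Dinh and Vu \cite{dinh-vu} proved them outside a pluripolar set of parameters in certain analytic families of potentials. Cunningham \cite{cunningham} recently extended this to even dimensions, and showed that for Baire generic potentials in a ball the upper limit of the normalized integrated counting function is maximal. For strictly convex obstacles with pinched curvature, the resonances in each band near the real axis obey a Weyl law of order $r^{d-1}$ \cite{jin,sj-zw}. Sj\"ostrand \cite{sj-weyl} obtained a Weyl law near the real axis for randomly perturbed potentials. On the negative side, there are complex potentials with no resonances \cite{ch-complex}. We know of no earlier example of an obstacle without Weyl asymptotics.

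Theorem \ref{thm:main} follows from a statement about generic coefficients. The spaces $\mathcal A_\delta$ below are Hilbert spaces of real analytic functions, defined in Section \ref{ss:setup}.

\begin{thm}\label{thm:generic}
Let $d\geq2$ and $0<b<b_0$. There are $c,\delta_0>0$ with the following property. Let $\mathcal X$ be $C^\infty(\partial\mco_b;\R)$, or $\mathcal A_\delta$ with $0<\delta<\delta_0$. Then for all $\gamma$ in a dense $G_\delta$ subset of $\mathcal X$ and all $k$,
\begin{gather}
\limsup_{r\to\infty}\frac{n_k^\gamma(r)}{r^d}-\liminf_{r\to\infty}\frac{n_k^\gamma(r)}{r^d}\geq c,\label{eq:osc}\\
\limsup_{r\to\infty}\frac{n_k^\gamma(r)-n_k^0(r)}{r^d}\geq c.\label{eq:neumann}
\end{gather}
\end{thm}

Here $n_k^0$ is the counting function of the Neumann problem. By (\ref{eq:neumann}), an arbitrarily small lower order term in the boundary condition changes the number of resonances at leading order. This does not happen for the eigenvalues of the interior problem. Our argument depends on varying $\gamma$, and it does not decide whether the Dirichlet or Neumann problem always has a Weyl law.

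The proof uses a function $W(\lambda)$, independent of $\gamma$, which to leading order bounds the logarithm of the scattering determinant from above. At any sufficiently high frequency, an exponentially small change of $\gamma$ makes this bound nearly sharp. Here we adapt Sj\"ostrand's iterative method for raising small singular values \cite{sj-mult}. On the other hand, for a dense set of $\gamma$ the boundary can be moved inside its complexification without changing the determinant, as in the method of Aguilar and Combes \cite{a-c}. For an elongated ellipsoid we construct such a deformation which improves the bound by a multiple of $|\lambda|^d$ in a sector. A Baire argument, used earlier for resonances by Christiansen and Hislop \cite{ch-hi1}, produces coefficients which show each behavior along its own sequence of frequencies. That analyticity can improve upper bounds on determinants and on resonance counts is known from \cite{m-s,sj-analytic}.

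Section \ref{s:prelim} relates the counting function to the determinant and introduces $W$ and the deformations. The perturbations are constructed in Section \ref{s:perturb}, and the improved upper bound is proved in Section \ref{s:gain}. Section \ref{s:proof} completes the proofs.

\subsection{Set-up and notation}\label{ss:setup}
Let $0<b<1/4$, $\mco=\mco_b$ and $\Gamma=\partial\mco$. For $X\in\C^d$ write $X^2=\sum X_j^2$, and set
\[
q(X)=X_1^2+b^{-2}(X')^2,\qquad\Gamma_\C=\{q=1\},\qquad\bn=\tfrac12\nabla q.
\]
On $\Gamma$ we use the measure $d\mu=dS/|\bn|$ and the derivative $\partial_\bn=\bn\cdot\nabla$. The boundary condition becomes
\[
\partial_\bn v=\beta v,\qquad\beta=|\bn|\gamma,
\]
and from now on we use $\beta$ as the parameter.

The map $x\mapsto(x_1,x'/b)$ identifies $\Gamma$ with $\Sp^{d-1}$, and $\mu$ with a multiple of surface measure. We can therefore expand $u=\sum u_\ell$ in spherical harmonics on $\Gamma$. Let $\Pi_L$ be the orthogonal projection onto polynomials of degree at most $L$, a space of dimension $O(L^{d-1})$. The space $\mathcal A_\delta$ consists of the real $\gamma$ for which $\sum e^{2\delta\ell}\|\beta_\ell\|_{L^2}^2<\infty$. Coefficients with polynomial $\beta$ are dense both in $\mathcal A_\delta$ and in $C^\infty$.

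Except in Section \ref{s:gain}, constants $C,c>0$ may depend on $d$, $b$ and a compact set $Z\subset\C_+$, but not on $\beta$ or $k$. The meaning of ``$r$ large'' may depend on everything that has been fixed, including $\beta$ and $k$.

For a trace class operator $A$ with singular values $s_j(A)$, put $\mce(A)=\sum\log(1+s_j(A))$. We use Weyl's inequality and the inequality of Rotfel'd (see \cite{s-s}):
\begin{equation}\label{eq:rot}
\log|\det(I+A)|\leq\mce(A),\qquad\mce(A+A')\leq\mce(A)+\mce(A').
\end{equation}
Operators built from plane waves $e^{i\lambda x\cdot\omega}$ with $x$ bounded and $|\lambda|\leq Cr$ have singular values satisfying
\begin{equation}\label{eq:sj}
s_j\leq\exp\big(Cr-j^{1/(d-1)}/C\big),
\end{equation}
as one sees by truncating the Taylor series in $\omega\in\Sp^{d-1}$. For $Y\geq2$, (\ref{eq:sj}) implies
\begin{equation}\label{eq:sums}
\begin{split}
\sum\log(1+Ys_j)&\leq C(r+\log Y)^d,\\
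\sum\log(1+Y\min(1,s_j))&\leq C(r+\log Y)^{d-1}\log Y.
\end{split}
\end{equation}

\section{Preliminary estimates on the scattering determinant}\label{s:prelim}

\subsection{Counting zeros}
Let $S(\lambda)$ be the scattering matrix, fix $k$, and set
\[
f_\beta(\lambda)=\det\big(I+k(S(\lambda)-I)\big),\qquad u_{\beta,r}(z)=r^{-d}\log|f_\beta(rz)|.
\]
We recall the following facts.
\begin{enumerate}
\item The function $f_\beta$ is holomorphic for $0\leq\arg\lambda\leq\pi$ and $|\lambda|$ large. Its number of zeros in $\C_+\cap\{|\lambda|<r\}$ is $n_k^\gamma(r)+O(1)$. See \cite[Corollary 4.9]{ch-hi2} for even $d$ and \cite{nedelec,pe-zw} for odd $d$.
\item For $\tau>0$, $S(\tau)$ is unitary. Up to conjugation by the antipodal map, $S(e^{i\pi}\tau)$ is $S(\tau)^*$ for odd $d$ and $2I-S(\tau)^*$ for even $d$ \cite[Proposition 2.1]{ch-hi2}.
\item $\|S(\tau)-I\|_{\rm tr}=O(\tau^{d-1})$ as $\tau\to\infty$. This is \cite[Lemma 2.2]{ch-sharp}, whose hypothesis on the resolvent holds for Robin obstacles; see \cite[Section 4]{ch-sharp}.
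\item A continuous branch of $\arg\det S(\tau)$ equals $a_d\operatorname{vol}(\mco)\tau^d+o(\tau^d)$, where $a_d$ depends only on $d$ \cite{ch-phase}.
\item $S(\lambda)-I=E_1(\lambda)(P_\gamma-\lambda^2)^{-1}E_2(\lambda)$, where $E_1,E_2$ are independent of $\gamma$ and satisfy (\ref{eq:sj}) with $r=|\lambda|$. This is the formula of \cite[Proposition 2.1]{pe-zw}.
\end{enumerate}
Let $N_\beta(r)=\int_1^rn_k^\gamma(t)\,dt/t$.

\begin{lemma}\label{l:jensen}
For $\Im\lambda\geq0$ and $|\lambda|$ large, $\log|f_\beta(\lambda)|\leq C|\lambda|^d$. Moreover there is an $\alpha$, independent of $\beta$ and $k$, such that
\begin{equation}\label{eq:jensen}
N_\beta(r)=\frac1{2\pi}\int_0^\pi\log|f_\beta(re^{i\phi})|\,d\phi+\alpha r^d+o(r^d).
\end{equation}
\end{lemma}

\begin{proof}
For $\tau>0$,
\[
f_\beta(\tau)=\det S(\tau)\,\det\big(I+(k-1)(I-S(\tau)^*)\big).
\]
By (2), $f_\beta(e^{i\pi}\tau)$ is $\overline{f_\beta(\tau)}$ for odd $d$ and $\det(I+k(I-S(\tau)^*))$ for even $d$. The eigenvalues of $I-S(\tau)^*$ have nonnegative real part. By (3), the two determinants containing this operator therefore have continuous logarithms which are $O(\tau^{d-1})$. So on both real half-lines $\log|f_\beta|=O(\tau^{d-1})$, and the leading term of $\arg f_\beta$ is determined by (4). The argument principle in a half annulus gives
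\[
2\pi n_k^\gamma(t)=t\partial_t\int_0^\pi\log|f_\beta(te^{i\phi})|\,d\phi+\arg f_\beta(t)-\arg f_\beta(e^{i\pi}t)+O(1)
\]
for almost every large $t$. Integrating proves (\ref{eq:jensen}).

For large $\lambda\in\C_+$ the resolvent has norm at most $1/\Im\lambda$. Hence (5) and (\ref{eq:sums}) give $\log|f_\beta(\lambda)|\leq C(|\lambda|+\log^+(1/\Im\lambda))^d$. The singularity at $\Im\lambda=0$ is integrable. We remove it by bounding $\log|f_\beta|$ by its Poisson integral in half discs of radius $2$ centered on the real axis.
\end{proof}

For $0\leq\epsilon<\pi/2$ define
\[
Z_\epsilon=\{\rho e^{i\phi}:\ 1\leq\rho\leq e,\ \epsilon\leq\phi\leq\pi-\epsilon\},\qquad d\varpi=\sin(\pi\log\rho)\,\frac{d\rho}\rho\,d\phi.
\]
By (\ref{eq:jensen}),
\begin{equation}\label{eq:mean}
\int_{Z_0}u_{\beta,r}\,d\varpi=2\pi\int_1^e\big(r^{-d}N_\beta(r\rho)-\alpha\rho^d\big)\sin(\pi\log\rho)\frac{d\rho}\rho+o(1).
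\end{equation}

\begin{lemma}\label{l:ends}
There is a $C_0$, depending only on $d$ and $b$, such that $\big|\int_{Z_0\setminus Z_\epsilon}u_{\beta,r}\,d\varpi\big|\leq C_0\epsilon$ for large $r$.
\end{lemma}

\begin{proof}
By Lemma \ref{l:jensen}, $F(s,\phi)=C-u_{\beta,r}(e^{s+i\phi})$ is nonnegative and superharmonic near $[0,1]\times(0,\pi)$. Let $g(\phi)=\int_0^1F(s,\phi)\sin(\pi s)\,ds$. Two integrations by parts, after mollifying, give $g''\leq\pi^2g$ in the sense of distributions. Since $N_\beta\geq0$, (\ref{eq:mean}) gives $\int_0^\pi g\leq C$. Thus $g$ differs by a uniformly bounded function from a nonnegative concave function with bounded integral. Such a concave function is at most twice its mean, so $0\leq g\leq C$.
\end{proof}

\subsection{Layer potentials and complex deformations}
Let $\lambda=rz$, with $z$ in a compact set $Z\subset\C_+$. The outgoing fundamental solution is
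\[
G(x)=\lambda^{d-2}g(\lambda|x|),\qquad g(w)=\tfrac i4(2\pi w)^{1-d/2}H^{(1)}_{d/2-1}(w).
\]
Let $\mathsf S$ and $\mathsf D$ be the operators on $L^2(\Gamma,\mu)$ with kernels $G(x-y)$ and $\partial_{\bn(y)}G(x-y)$, and set
\[
B_\beta=\tfrac12-\mathsf D+\mathsf S\beta.
\]

By a \emph{deformation} we mean a family of smooth maps $\iota_\zeta:\Gamma\to\Gamma_\C$, holomorphic in $\zeta$, with $\iota_0$ the inclusion and $\iota_\zeta(\Gamma)=\Gamma$ for small real $\zeta$. For such real $\zeta$, conjugation by $u\mapsto u\circ\iota_\zeta$ turns an operator $A$ with kernel $A(x,y)$ into the operator $A^\zeta$ with kernel
\[
A(\iota_\zeta x,\iota_\zeta y)J_\zeta(y).
\]
The Jacobian $J_\zeta$ is holomorphic in $\zeta$, because $\mu$ is given by a holomorphic form on $\Gamma_\C$.

We call $(z,\zeta)$ \emph{admissible} if there is a $c>0$ such that, for all $s\in[0,1]$ and $x,y\in\Gamma$, the number $z^2(\iota_{s\zeta}x-\iota_{s\zeta}y)^2$ has a square root with imaginary part at least $c|x-y|$. This is an open condition, and it holds when $\zeta=0$.

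\begin{lemma}\label{l:B}
Let $\beta$ be a polynomial. On any compact set of admissible pairs, $B_\beta^\zeta$ continues holomorphically in $\zeta$ along the segment $[0,\zeta]$, and $\|B^\zeta_\beta-\frac12\|=O(1/r)$ on $L^2$. For $\zeta=0$ this estimate holds uniformly for $\beta$ in bounded subsets of $C^0(\Gamma)$.
\end{lemma}

\begin{proof}
Put $X=\iota_\zeta x$ and $Y=\iota_\zeta y$, and let $w$ be the square root of $\lambda^2(X-Y)^2$ in $\C_+$. On $\Gamma_\C$ we have $\bn(Y)\cdot(X-Y)=-\frac12q(X-Y)$. So, apart from the Jacobian, the continued kernels of $\mathsf S$ and $\mathsf D$ are
\[
\lambda^{d-2}g(w),\qquad\lambda^{d-2}wg'(w)\frac{q(X-Y)}{2(X-Y)^2}.
\]
In closed subsectors of $\C_+$, $|g(w)|+|wg'(w)|\leq C|w|^{3/2-d}e^{-\Im w/2}$. Both kernels are therefore $O\big(r^{d-2}(r|x-y|)^{3/2-d}e^{-cr|x-y|}\big)$, and Schur's test gives the lemma.
\end{proof}

Let $H=H^1(\Gamma)$. For $h\in H$ let $\tilde h$ solve $(\Delta+\lambda^2)\tilde h=0$ in $\mco$ with boundary value $h$. Put $\mcn h=\partial_\bn\tilde h$ and $\mcn_\beta=\mcn-\beta$. Subtracting the harmonic extension of $h$ and applying the Dirichlet resolvent gives
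\begin{equation}\label{eq:dn}
\|\tilde h\|_{L^2(\mco)}\leq C\|h\|_H,\qquad\|\mcn h\|_{L^2(\Gamma)}\leq Cr^2\|h\|_H.
\end{equation}
Green's formula gives $\frac12+\mathsf D=\mathsf S\mcn$, so $B_\beta=I-\mathsf S\mcn_\beta$. For large $r$ we define a bilinear form on $H$, of norm at most $Cr^2$, by
\[
M_\beta(h,h')=\int_\Gamma(B_\beta^{-1}h)(\mcn_\beta h')\,d\mu.
\]
Since $\mathsf S$ and $\mcn_\beta$ equal their transposes, $M_\beta$ is symmetric and
\begin{equation}\label{eq:diff}
(M_{\beta+p}-M_\beta)(h,h')=-\int_\Gamma p\,(B_{\beta+p}^{-1}h)(B_\beta^{-1}h')\,d\mu.
\end{equation}

Let $e_\omega(x)=e^{i\lambda x\cdot\omega}$. By the jump relations, $e_\omega$ plus the single layer potential of $\mcn_\beta B_\beta^{-1}e_\omega$ satisfies the exterior Robin condition. Reading off the far field, we see that $k(S(\lambda)-I)$ has kernel $\kappa M_\beta(e_\omega,e_{-\omega'})$, where $\kappa$ is $k\lambda^{d-2}$ times a nonzero dimensional constant. The usual changes of convention for $S$ do not affect $f_\beta$. Introduce the symmetric tensor
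\[
\bT=\kappa\int_{\Sp^{d-1}}e_\omega\otimes e_{-\omega}\,d\omega\in H\otimes H,
\]
which we also view as an operator $H'\to H$. Then
\begin{equation}\label{eq:f}
f_\beta(\lambda)=\det(I+\bT M_\beta).
\end{equation}
The singular values $s_j$ of $\bT$ satisfy (\ref{eq:sj}). We set
\[
W(\lambda)=\sum\log(1+s_j),\qquad W_r(z)=r^{-d}W(rz).
\]
By (\ref{eq:rot}) and (\ref{eq:sums}), $0\leq W_r\leq C$ on $Z$, and
\begin{equation}\label{eq:upper}
u_{\beta,r}\leq W_r+o(1)
\end{equation}
uniformly on $Z$ and for bounded $\beta$.

Cyclicity turns (\ref{eq:f}) into $f_\beta=\det(I+B_\beta^{-1}R_\beta)$, where $R_\beta$ has the smooth kernel
\[
\kappa\big(\partial_{\bn(y)}-\beta(y)\big)\int_{\Sp^{d-1}}e^{i\lambda(x-y)\cdot\omega}\,d\omega.
\]
For polynomial $\beta$, admissible $(z,\zeta)$ and large $r$, it follows that
\begin{equation}\label{eq:fdef}
f_\beta(\lambda)=\det\big(I+(B_\beta^\zeta)^{-1}R_\beta^\zeta\big).
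\end{equation}
Indeed, the right side is holomorphic near $[0,\zeta]$ and is constant for small real $\zeta$.

\begin{lemma}\label{l:band}
There is a $C_1$ such that for every polynomial $\beta$, all $z\in Z$ and large $r$, the operators $(I-\Pi_{C_1r})\bT$ and $(I-\Pi_{C_1r})B_\beta^{-1}\bT$ have norm at most $e^{-r}$ from $H'$ to $H$.
\end{lemma}

\begin{proof}
Let $h=\bT\psi$ with $\|\psi\|\leq1$. Then $h$ is entire and is bounded by $e^{Cr}$ near $\Gamma$. Let $\iota_\zeta$ be the rotation through angle $\zeta$ in a coordinate plane, transferred from $\Sp^{d-1}$ to $\Gamma$. For real $\zeta$ it acts on functions as $e^{i\zeta L}$ with $L$ self-adjoint. It is admissible for $z\in Z$ and $|\zeta|\leq\zeta_0$, where $\zeta_0>0$ is independent of $\beta$.

Let $u=B_\beta^{-1}h$. By Lemma \ref{l:B}, $e^{i\zeta L}u=(B_\beta^\zeta)^{-1}(h\circ\iota_\zeta)$ continues to $|\zeta|\leq\zeta_0$ with norm at most $e^{Cr}$. Hence $\|e^{\pm\zeta_0L}u_\ell\|\leq e^{Cr}$. The sum of $L^2$ over all coordinate planes acts on $u_\ell$ as $\ell(\ell+d-2)$, so for some plane $\|Lu_\ell\|\geq\ell\|u_\ell\|/d$. Jensen's inequality for the convex function $s\mapsto\cosh(2\zeta_0\sqrt s)$ now gives $\|u_\ell\|\leq e^{Cr-\zeta_0\ell/d}$. The same argument applies to $h$. Summing over $\ell>C_1r$ proves the lemma.
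\end{proof}

\section{Perturbations which make the determinant large}\label{s:perturb}

This section shows that (\ref{eq:upper}) is nearly attained by exponentially small perturbations of a given polynomial. The iteration follows \cite{sj-mult}. We must first factor out the exponentially large singular values of $\bT$.

\begin{lemma}\label{l:points}
There is a $C_2$, depending only on $d,b,Z$, with the following property. Fix a real polynomial $\beta_0$, a number $0<\eta\leq1$ and an integer $J$. For large $r$ and any $z_1,\dots,z_J\in Z$ there is a real polynomial $p$ with
\begin{equation}\label{eq:p}
\deg p\leq2C_1r,\qquad\|p\|_{L^\infty(\Gamma)}\leq e^{-\eta r},
\end{equation}
such that $u_{\beta_0+p,r}(z_i)\geq W_r(z_i)-C_2\eta$ for $1\leq i\leq J$.
\end{lemma}

\begin{proof}
We first work at one point $\lambda=rz$. Throughout, $\beta$ is a real polynomial with $\|\beta-\beta_0\|_{L^\infty}\leq e^{-\eta r}$.

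The Takagi factorization of the symmetric tensor $\bT$ is $\bT=\sum s_j\phi_j\otimes\phi_j$, with $\phi_j$ orthonormal in $H$. On $\ell^2$ define
\[
\mathsf M_\beta=\big(M_\beta(\phi_i,\phi_j)\big),\qquad D=\operatorname{diag}\Big(\frac{s_j}{1+s_j}\Big),\qquad F_\beta=I-D+\mathsf M_\beta D.
\]
Then (\ref{eq:f}) becomes
\begin{equation}\label{eq:factor}
f_\beta(\lambda)=e^{W(\lambda)}\det F_\beta.
\end{equation}
The matrix $DF_\beta$ is symmetric. By (\ref{eq:diff}), $\|F_{\beta+p}-F_\beta\|\leq C\|p\|_{L^\infty}$.

Let $V_\beta(\tau)$ be the spectral subspace of $|F_\beta|$ for $[0,\tau)$. We always take $\tau\leq e^{-\eta r}$. Since $F_\beta-I=(\mathsf M_\beta-I)D$, (\ref{eq:sj}) gives $\dim V_\beta(\tau)\leq Cr^{d-1}$. For $v\in\ell^2$ put
\[
h_v=\sum(Dv)_j\phi_j,\qquad u_v=B_{\beta_0}^{-1}h_v.
\]

\emph{Step 1.} We claim that there is a constant $a$ such that for each nonzero subspace $V_1\subset V_\beta(\tau)$ there is a real polynomial $p_1$, with $\deg p_1\leq2C_1r$ and $\|p_1\|_{L^\infty}\leq1$, for which all singular values of the bilinear form
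\begin{equation}\label{eq:form}
(v,v')\mapsto\int_\Gamma p_1u_vu_{v'}\,d\mu
\end{equation}
on $V_1$ are at least $r^{-a}$.

Let $v\in V_1$ be a unit vector. From $v=F_\beta v+(I-\mathsf M_\beta)Dv$ we get $\|h_v\|_H=\|Dv\|\geq cr^{-2}$. Also $h_v=\bT\psi$ with $\|\psi\|\leq1$, so Lemma \ref{l:band} applies. It gives first $\|h_v\|_{L^2}\geq cr^{-3}$, and then, for $\hat u_v=\Pi_{C_1r}u_v$,
\[
\|u_v-\hat u_v\|_{L^2}\leq Ce^{-r},\qquad\|\hat u_v\|_{L^2}\geq cr^{-3}.
\]
The functions $\hat u_v$, $v\in V_1$, thus form a space of dimension $n=\dim V_1$. Choose points $x_1,\dots,x_n\in\Gamma$ which maximize the modulus of the evaluation determinant of a basis of this space. Cramer's rule gives $\sup|\hat u_v|\leq\sum_i|\hat u_v(x_i)|$. So the map $v\mapsto(\hat u_v(x_i))\in\C^n$ has an inverse of norm at most $r^C$, and the form $\sum_i\hat u_v(x_i)\hat u_{v'}(x_i)$ has all singular values at least $r^{-C}$.

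This form equals $\int p_2\hat u_v\hat u_{v'}\,d\mu$, where $p_2=\Pi_{2C_1r}\sum\delta_{x_i}$ is a real polynomial with $\|p_2\|_{L^\infty}\leq r^C$. Take $p_1=r^{-C}p_2$. Replacing $\hat u$ by $u$ changes the form by $O(e^{-r})$, which proves the claim.

\emph{Step 2.} Let $t=\tau r^{-a-1}$ and $\tau_1=tr^{-a-1}$. We claim that there is a real polynomial $p$, with $\deg p\leq2C_1r$ and $\|p\|_{L^\infty}\leq t$, such that
\begin{equation}\label{eq:halve}
\dim V_{\beta+p}(\tau_1)\leq\tfrac12\dim V_\beta(\tau).
\end{equation}
Put $V=V_\beta(\tau)$ and $V_1=V_\beta(\tau_1)$. If $\dim V_1\leq\frac12\dim V$, take $p=0$. Otherwise take $p=tp_1$ with $p_1$ from Step 1, and write $F=F_\beta$, $F'=F_{\beta+p}$. By (\ref{eq:diff}), the form $(Dv')^t(F'-F)v$ differs from $-t$ times (\ref{eq:form}) by $O(te^{-\eta r})$. Its singular values on $V_1$ are therefore at least $tr^{-a}/2$.

Let $v=v_1+v_2$ be a unit vector with $v_1\in V_1$ and $v_2\in V^\perp$. As $Fv_1\perp Fv_2$,
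\[
\|F'v\|\geq\tau\|v_2\|-Ct.
\]
This is at least $\tau_1$ unless $\|v_2\|\leq Cr^{-a-1}$. In that remaining case $\|v_1\|\geq1/2$, and we choose a unit vector $v'\in V_1$ with $|(Dv')^t(F'-F)v_1|\geq tr^{-a}/4$. The symmetry of $DF$ gives $|(Dv')^tFv|=|(Dv)^tFv'|\leq\tau_1$. Hence
\[
\|F'v\|\geq|(Dv')^tF'v|\geq\tfrac14tr^{-a}-\tau_1-Ct\|v_2\|\geq\tau_1.
\]
So $\|F'v\|\geq\tau_1\|v\|$ on a subspace of codimension $\dim V-\dim V_1$, and (\ref{eq:halve}) follows.

\emph{Step 3.} Start at $z_1$ with $\beta=\beta_0$ and $\tau=e^{-\eta r}$. After at most $C\log r$ applications of Step 2 there are no singular values below a threshold $\tau_*\geq e^{-\eta r-C(\log r)^2}$. Repeat the procedure at $z_2$, starting from $\tau=\tau_*$, and so on. The later perturbations have total size $O(\tau_*/r)$, so the singular values at $z_1$ remain at least $\tau_*/2$. The same holds at each subsequent point.

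The sum $p$ of all the perturbations satisfies (\ref{eq:p}), and $\|F_{\beta_0+p}^{-1}\|\leq e^{2\eta r}$ at every $z_i$. Omitting the subscript $\beta_0+p$, (\ref{eq:rot}) and (\ref{eq:sums}) give
\[
-\log|\det F|=\log\big|\det\big(I-F^{-1}(\mathsf M-I)D\big)\big|\leq C_2\eta r^d.
\]
Now use (\ref{eq:factor}).
\end{proof}

\begin{prop}\label{p:large}
Let $Z=Z_\epsilon$ with $\epsilon>0$, let $\beta_0$ be a real polynomial, and let $0<\eta\leq1$. Every sequence tending to infinity has a subsequence $r_j$ for which there are real polynomials $p_j$, satisfying (\ref{eq:p}) with $r=r_j$, such that
\[
\liminf_{j\to\infty}\int_{Z_\epsilon}(u_{\beta_0+p_j,r_j}-W_{r_j})\,d\varpi\geq-C_2\eta\,\varpi(Z_\epsilon).
\]
\end{prop}

\begin{proof}
For each $j$ divide $Z_\epsilon$ into finitely many cells of diameter at most $1/j$. Take $r_j$ so large that Lemma \ref{l:points} applies to one point from each cell. Choose these points so that $W_{r_j}$ is within $1/j$ of its supremum on the cell, and let $p_j$ be given by the lemma.

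The functions $u_j=u_{\beta_0+p_j,r_j}$ are subharmonic and uniformly bounded above near $Z_\epsilon$. They are at least $-C_2\eta$ at the chosen points. By \cite[Theorem 4.1.9]{ho1}, a subsequence converges in $L^1_{\rm loc}$ to a subharmonic function $u$. The sub-mean value property gives $\limsup u_j(z_j)\leq u(z)$ whenever $z_j\to z$. Taking for $z_j$ the chosen point in the cell containing $z$, we obtain $u\geq\limsup W_{r_j}-C_2\eta$ on $Z_\epsilon$. The $W_{r_j}$ are uniformly bounded, so Fatou's lemma finishes the proof.
\end{proof}

\section{A better upper bound for polynomial coefficients}\label{s:gain}

In this section
\[
z=1+i\theta,\qquad\lambda=rz,\qquad\theta_0\leq\theta\leq2\theta_0\leq1,\qquad K=\log(1/b),
\]
and constants without subscripts depend only on $d$. We show that $W(\lambda)$ is at least of order $(r\theta)^dK^{2-d}$. For suitable $\theta_0$ and small $b$, we then show that $\log|f_\beta(\lambda)|$ is much smaller when $\beta$ is a polynomial.

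\begin{lemma}\label{l:Wlower}
There is a $c_1>0$, depending only on $d$, such that for each $\theta_0$, all sufficiently small $b$ and all large $r$,
\[
W(\lambda)\geq c_1(r\theta)^dK^{2-d}.
\]
\end{lemma}

\begin{proof}
We test $\bT$ against derivatives at points of the axis. Let $|x|\leq1/2$, and let $P$ be a polynomial of degree at most $r$, with $\|P\|_1$ the sum of the moduli of its coefficients. The ball of radius $b/2$ about $(x,0)$ lies in $\mco$, and $\tilde h(y)e^{\lambda s}$ is harmonic in $(y,s)\in\mco\times\R$. Interior estimates for harmonic functions and (\ref{eq:dn}) give
\begin{equation}\label{eq:functional}
\big|P(-i\nabla/\lambda)\tilde h(x,0)\big|\leq C_{b,\theta_0}\,e^{rb}(C/b)^{\deg P}\|P\|_1\|h\|_H.
\end{equation}
This functional sends $e_\omega$ to $P(\omega)e^{i\lambda x\omega_1}$.

For a small constant $c'$ to be chosen, let $N=\lfloor c'r\theta\rfloor$ and $L=c'r\theta/K$, and suppose $b\leq c'\theta_0/2$. Put $x_j=\frac14+\frac j{4N}$ for $0\leq j<N$. Let $Y$ run over a real orthonormal basis of the spherical harmonics on $\Sp^{d-2}$ of degree $\ell\leq L$, regarded as homogeneous polynomials in $\omega'$. There are at least $cL^{d-2}$ of them, and $\|Y\|_1\leq C^{\ell+1}$. When $d=2$ they are multiples of $1$ and $\omega_2$. Set
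\[
\alpha=\ell+\tfrac{d-3}2,\qquad\Theta(t)=2+(1+t)z/\bar z.
\]

In the first factor of $\bT/\kappa$ use the functionals with $P=Y(\omega')\Theta(\omega_1)^{\lceil\alpha\rceil}$ at the points $x_j$. In the second use $P=Y(\omega')$ at the points $-x_{j'}$. The resulting matrix is block diagonal in $Y$, and up to sign each block has entries
\[
\int_{-1}^1e^{i\lambda(x_j+x_{j'})t}(1-t^2)^\alpha\,\Theta(t)^{\lceil\alpha\rceil}\,dt.
\]
Move the contour to the two rays $t=\pm1+is/z$, $s>0$. The ray from $1$ contributes at most $C^{\ell+1}$ to each entry. On the ray from $-1$ we have $\Theta(t)=\overline{1-t}$. Its contribution is $(i/z)^{\alpha+1}e^{-i\lambda x_j}\mathsf H_{jj'}e^{-i\lambda x_{j'}}$, where
\[
\mathsf H_{jj'}=\int_0^\infty e^{-rs(x_j+x_{j'})}s^\alpha\,|2-is/z|^{2\lceil\alpha\rceil}(2-is/z)^{\alpha-\lceil\alpha\rceil}\,ds.
\]

Here $\alpha-\lceil\alpha\rceil$ is $0$ or $-\frac12$, $|2-is/z|\geq1$, and $|\arg(2-is/z)|\leq3\pi/4$. So the product of the last two factors has positive real part, and this real part is at least $c$ for $s\leq1$. Keep only $N/r\leq s\leq2N/r$ and substitute $y=e^{-rs/(4N)}$. For $\xi\in\C^N$ this gives
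\begin{align*}
\Re\langle\mathsf H\xi,\xi\rangle&\geq ce^{-N}(N/r)^{\alpha+1}\int_{e^{-1/2}}^{e^{-1/4}}\Big|\sum_j\xi_jy^j\Big|^2dy\\
&\geq C^{-N}(N/r)^{\alpha+1}|\xi|^2.
\end{align*}
The last step is the usual bound for the coefficients of a polynomial in terms of its norm on a fixed interval.

Now $|e^{-i\lambda x_j}|\geq e^{r\theta/4}$, $N/r\geq b$, and $C^N(C/b)^Le^{rb}\leq e^{Cc'r\theta}$. For large $r$, all singular values of each block are therefore at least $e^{(1/2-Cc')r\theta}$, while the functionals (\ref{eq:functional}) have norm at most $e^{Cc'r\theta}$. The size of the matrix is polynomial in $r$. If $c'$ is small, it follows that at least $cNL^{d-2}$ singular values of $\bT$ exceed $e^{r\theta/4}$.
\end{proof}

We next construct the deformation. Let $m$ be a smooth function on $[-1,1]$ with $m'>0$ and with $m(t)=t$ near $\pm1$. Fix $\theta_0>0$ with $2\theta_0\sup m'\leq1$. Write points of $\Gamma$ as $x=(t,b\sqrt{1-t^2}\,\sigma)$ with $\sigma\in\Sp^{d-2}$, and define
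\[
\iota_\zeta x=\big(\tau,b\sqrt{1-\tau^2}\,\sigma\big),\qquad\tau=t+\zeta(m(t)-t).
\]
This is the identity near the two tips of the ellipsoid. We shall take $\zeta=i\theta/z$.

\begin{lemma}\label{l:adm}
For small $b$, the pair $(z,i\theta/z)$ is admissible for all $\theta\in[\theta_0,2\theta_0]$. The point $X(x)=z\,\iota_{i\theta/z}x$ satisfies $X_1=t+i\theta m(t)$ and $|X'|\leq2b$.
\end{lemma}

\begin{proof}
Let $\zeta=si\theta/z$ with $0\leq s\leq1$. Then
\[
A(t):=z\tau=t+i\theta\big((1-s)t+sm(t)\big).
\]
All difference quotients of $A$ have modulus in $[1,\sqrt2]$ and argument in $[\theta',\pi/4]$, where $\theta'=\arctan(\theta_0\inf m')$. Let $E(t)=z\sqrt{1-\tau^2}$. Since $E(t)^2=(A(1)-A(t))(A(t)-A(-1))$, the argument of $E(t)$ also lies in $[\theta',\pi/4]$, and $|E(t)|/\sqrt{1-t^2}\in[1,\sqrt2]$. This proves the second statement. For two points $x,y$ with coordinates $(t,\sigma)$ and $(t',\sigma')$,
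\begin{multline*}
z^2(\iota_\zeta x-\iota_\zeta y)^2=(A(t)-A(t'))^2+b^2(E(t)-E(t'))^2\\+b^2E(t)E(t')|\sigma-\sigma'|^2.
\end{multline*}
The first and third terms have arguments in $[2\theta',\pi/2]$. If neither $t$ nor $t'$ lies in the support of $m(t)-t$, the second term has argument $2\arg z$, which is in the same interval. Otherwise one of $t,t'$ lies in a fixed compact subset of $(-1,1)$, and the second term is $O_m(b^2)$ times the first.

For small $b$, in both cases, the sum has argument in $[\theta',2\pi/3]$ and modulus comparable to the sum of the moduli of its terms. The latter is comparable to $|x-y|^2$, by the same identity with $\theta=0$. This proves admissibility.
\end{proof}

We estimate (\ref{eq:fdef}) by cutting the kernel into blocks and expanding each in a Taylor series, in the manner of the fast multipole method \cite{g-r}. For $a\in\{1,\omega_1,\dots,\omega_d\}$ let
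\[
k_a(X)=r^d\int_{\Sp^{d-1}}e^{irX\cdot\omega}a(\omega)\,d\omega.
\]
For intervals $I,I'\subset[-1,1]$, let $A^a_{I,I'}$ be the operator on $L^2(\Gamma)$ with kernel $k_a(X(x)-X(y))$ restricted to $x_1\in I$, $y_1\in I'$. Define
\[
\cost(I,I')=\limsup_{b\to0}K^{d-2}\limsup_{r\to\infty}\ \sup_{\theta,a}\ (r\theta)^{-d}\mce(A^a_{I,I'}).
\]
This quantity is symmetric and is monotone in each interval. By (\ref{eq:rot}) it is subadditive when a rectangle $I\times I'$ is cut into finitely many rectangles.

\begin{lemma}\label{l:cost}
With a constant $C$ depending only on $d$:
\begin{enumerate}
\item[(a)] if $M\geq2$ and $\operatorname{dist}(I,I')\geq2M\min(|I|,|I'|)$, then
\[
\cost(I,I')\leq C(\osc_{I\cup I'}m)^d/\log M;
\]
\item[(b)] $\cost(I,I)\leq C(|I|/\theta_0)^d$;
\item[(c)] $\cost(I,I)\leq C(|I|\sup_Im')^d$.
\end{enumerate}
\end{lemma}

\begin{proof}
We prove (a) and (b) together, taking $M=2$ and $I'=I$ in (b). We may assume $\varrho=|I|\leq|I'|$. Let $t_0$ be the midpoint of $I$ and $a_0=t_0+i\theta m(t_0)$. For $x_1\in I$, the point $X(x)$ lies in the first of the sets
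\begin{align*}
\Omega_0&=\{|X_1-a_0|\leq\varrho,\ |X'|\leq2b\},\\
\Omega&=\{|X_1-a_0|\leq M\varrho,\ |X'|\leq2\sqrt b\}.
\end{align*}
Let $X\in\Omega$ and $Y=X(y)$ with $y_1\in I'$.

In case (a), $\Re(X_1-Y_1)$ has a fixed sign and modulus at least $M\varrho$. For small $b$ the root $w=\sqrt{(X-Y)^2}$ with positive real part is holomorphic in $X$ and equals $\pm(X_1-Y_1)+O(b/\varrho)$. Up to a constant and a power of $r$, the function $k_a(X-Y)$ is $w^{1-d/2}J_{d/2-1}(rw)$ or one of its first derivatives in $X$. Write the Bessel function as a sum of two Hankel functions. Their standard bounds in $\Re w>0$ show that $k_a(X-Y)$ is a sum of two holomorphic solutions of $(\Delta_X+r^2)v=0$, each of the form
\begin{equation}\label{eq:piece}
e^{i\varsigma r(X_1-Y_1)}g(X,y),\qquad|g|\leq e^{r\delta}.
\end{equation}
Here $\varsigma=\pm1$, $\delta=Cb/\varrho$, and $r$ is large. In case (b), $k_a(X-Y)$ itself has the form (\ref{eq:piece}), with $\varsigma=0$ and $\delta=4\varrho$ for small $b$.

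Apply the kernel (\ref{eq:piece}) to a unit vector $\psi\in L^2(\Gamma)$ supported in $y_1\in I'$. The result is a solution $v$ of the Helmholtz equation on $\Omega$. Give its Taylor coefficient at $(a_0,0)$ with multi-index $\alpha$ the weight $\alpha_1\log M+|\alpha'|K/2$. Take $b$ so small that $K/2\geq\log M$. The equation then expresses each coefficient with $\alpha_d\geq2$ through coefficients with smaller $\alpha_d$ and no larger weight. So all coefficients of weight less than $n$ vanish once $\psi$ satisfies at most
\[
2(1+n/\log M)(1+2n/K)^{d-2}
\]
linear conditions.

For such $\psi$, the coefficients of weight less than $n$ of $v_1=e^{-i\varsigma rX_1}v$ vanish too. If $X\in\Omega_0$, the function
\[
\xi\mapsto e^{-n\xi}\,v_1\big(a_0+M^\xi(X_1-a_0),\,e^{K\xi/2}X'\big)
\]
is holomorphic and bounded in $\Re\xi\leq1$. The maximum principle gives $|v_1(X)|\leq e^{-n}\sup_\Omega|v_1|$. Hence $|v(X(x))|\leq C_be^{R-n}$ for $x_1\in I$, where
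\[
R=r\big(\delta+|\varsigma|\,\theta\osc_{I\cup I'}m\big).
\]
By the min-max principle, at most $2(1+n/\log M)(1+2n/K)^{d-2}$ singular values of the operator exceed $C_be^{R-n}$. Summing over $n$ bounds its $\mce$ by $CR^dK^{2-d}/\log M+o(r^d)$. Letting $b\to0$ proves (a) and (b).

For (c), divide $I$ dyadically. Call two intervals of generation $j$ near if their distance is less than four times their length. There are at most $C2^j$ pairs of generation $j$ which are not near but have near parents. By (a), each costs at most $C(2^{-j}|I|\sup_Im')^d$. If we stop at generation $j$, the near pairs cost at most $C2^j(2^{-j}|I|/\theta_0)^d$ in total, by (b). Since $d\geq2$, summing and letting $j\to\infty$ gives (c).
\end{proof}

The total cost can be made small by letting $m$ increase in many small steps at widely separated distances from the tips.

\begin{lemma}\label{l:stairs}
For every $\varepsilon>0$ there is an $m$ as above with $\cost([-1,1],[-1,1])<\varepsilon$.
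\end{lemma}

\begin{proof}
Let $J\geq2$ be an integer and $Q\geq100J$. Put $w_i=Q^{-i}$ for $1\leq i<J$, $w_J=0$, and $s=1-|t|$. Choose a smooth even function $\chi(t)$, nondecreasing in $|t|$, as follows. It equals $1/J$ for $s\geq2w_1$. For $1\leq i<J$ it rises by $1/J$ across $w_i\leq s\leq2w_i$, with $|\chi'|\leq2/(Jw_i)$ there. It is locally constant elsewhere. Then $m(t)=t\chi(t)$ has $m'\geq1/J$ and equals $t$ near $\pm1$.

Cut $[-1,1]$ into the central interval $\mathcal P_0=\{s\geq10w_1\}$ and, on each side of it, the intervals
\begin{gather*}
\mathcal F_i=\{2w_i\leq s\leq10w_i\},\qquad\mathcal R_i=\{w_i\leq s\leq2w_i\},\\
\mathcal P_i=\{10w_{i+1}\leq s\leq w_i\},\qquad1\leq i<J.
\end{gather*}
Consider a pair of these pieces. If some $\mathcal P_i$ lies strictly between them, Lemma \ref{l:cost}(a) applies with $M=Q/40$. There are $O(J^2)$ such pairs, each of cost at most $C/\log Q$.

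Each of the remaining $O(J)$ pairs lies in an interval $\mathcal P_{i-1}\cup\mathcal F_i\cup\mathcal R_i\cup\mathcal P_i$. Both $U=\mathcal P_{i-1}\cup\mathcal F_i$ and $U=\mathcal F_i\cup\mathcal R_i\cup\mathcal P_i$ satisfy $|U|\sup_Um'\leq C/J$. If the pair lies in one of these, (c) bounds its cost by $CJ^{-d}$. Otherwise one piece is $\mathcal P_{i-1}$, and the other has length at most $w_i$ and lies at distance at least $8w_i$ from it. Then (a) with $M=2$ gives the same bound.

The total cost is at most $C(J^{1-d}+J^2/\log Q)$. Choose first $J$ and then $Q$ large.
\end{proof}

\begin{prop}\label{p:gain}
There are $\theta_0,b_0>0$, depending only on $d$, such that for $0<b<b_0$, every polynomial $\beta$, every $k$, and large $r$,
\[
\log|f_\beta(r(1+i\theta))|\leq W(r(1+i\theta))-\tfrac12c_1(r\theta)^dK^{2-d},\qquad\theta_0\leq\theta\leq2\theta_0.
\]
\end{prop}

\begin{proof}
Take $m$ from Lemma \ref{l:stairs} with $\varepsilon=c_1/(4d+4)$, and the corresponding $\theta_0$. For small $b$, Lemma \ref{l:adm} allows us to use (\ref{eq:fdef}) with $\zeta=i\theta/z$. By Lemma \ref{l:B}, $(B_\beta^\zeta)^{-1}R_\beta^\zeta$ is a sum of the $d+1$ operators $A^a_{[-1,1],[-1,1]}$, each multiplied on both sides by operators whose norms have product $O(1/r)$. So (\ref{eq:rot}) gives
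\[
\log|f_\beta(\lambda)|\leq\sum_a\mce\big(A^a_{[-1,1],[-1,1]}\big)\leq\tfrac12c_1(r\theta)^dK^{2-d}
\]
for small $b$ and large $r$. The operators $A^a$ do not involve $\beta$ or $k$, so neither does the smallness required of $b$. Now apply Lemma \ref{l:Wlower}.
\end{proof}

\section{Proof of Theorems \ref{thm:main} and \ref{thm:generic}}\label{s:proof}

\begin{proof}[Proof of Theorem \ref{thm:generic}]
Fix $b<b_0$. For $0<\epsilon<\arctan\theta_0$ put
\[
\mathcal I_\beta(r)=\int_{Z_\epsilon}u_{\beta,r}\,d\varpi,\qquad\mathcal W(r)=\int_{Z_\epsilon}W_r\,d\varpi.
\]
Use Proposition \ref{p:gain} in the sector $\theta_0\leq\Im z/\Re z\leq2\theta_0$, and (\ref{eq:upper}) elsewhere. This gives a $c_2>0$, independent of $\epsilon$ and $k$, such that
\begin{equation}\label{eq:gap}
\limsup_{r\to\infty}\big(\mathcal I_{\beta_0}(r)-\mathcal W(r)\big)\leq-4c_2\qquad\text{for every polynomial }\beta_0.
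\end{equation}
Fix $\epsilon$ with $C_0\epsilon\leq c_2/2$, where $C_0$ is from Lemma \ref{l:ends}. This determines $C_1$ and $C_2$ for $Z=Z_\epsilon$. Fix $\eta\in(0,1]$ with $C_2\eta\,\varpi(Z_\epsilon)<c_2$, and let $\delta_0=\eta/(2C_1)$. None of these choices depends on $k$. We regard $\mathcal X$ as a space of functions $\beta$. Polynomials satisfying (\ref{eq:p}) tend to zero as $r\to\infty$, both in $C^\infty$ and in $\mathcal A_\delta$ for $\delta<\delta_0$.

Fix $k$. Since $\mathcal W$ is bounded, there is a sequence $r_j\to\infty$ along which it has a limit $w$. Let $\mathcal U_i^-$ and $\mathcal U_i^+$ be the interiors in $\mathcal X$ of
\[
\bigcup_{j>i}\{\beta:\mathcal I_\beta(r_j)<w-3c_2\}\qquad\text{and}\qquad\bigcup_{j>i}\{\beta:\mathcal I_\beta(r_j)>w-c_2\},
\]
respectively. Suppose $r$ is large in terms of a bound for $\|\beta\|_{L^\infty}$. By (\ref{eq:f}), $f_\beta(r\,\cdot)$ is then holomorphic near $Z_\epsilon$ and depends continuously on $\beta\in C^0$. It is not identically zero, so $\mathcal I_\beta(r)$ is continuous in $\beta$.

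By (\ref{eq:gap}), every real polynomial belongs to $\mathcal U_i^-$. By Proposition \ref{p:large}, every real polynomial is a limit of points of $\mathcal U_i^+$. All these open sets are therefore dense. Let $\beta$ lie in their intersection over all $i$ and $k$, which is a dense $G_\delta$ by Baire's theorem. Then for each $k$,
\[
\limsup\mathcal I_\beta-\liminf\mathcal I_\beta\geq2c_2,\qquad\limsup(\mathcal I_\beta-\mathcal I_0)\geq3c_2,
\]
where the second inequality uses (\ref{eq:gap}) with $\beta_0=0$. By Lemma \ref{l:ends}, both left sides remain at least $c_2$ when $Z_\epsilon$ is replaced by $Z_0$.

Finally, let $C'=\frac{2\pi}d\int_1^e\rho^{d-1}\sin(\pi\log\rho)\,d\rho>0$. By (\ref{eq:mean}) and the definition of $N_\beta$, the two quantities formed with $Z_0$ are at most $C'$ times the left sides of (\ref{eq:osc}) and (\ref{eq:neumann}), respectively. This proves the theorem with $c=c_2/C'$.
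\end{proof}

\begin{proof}[Proof of Theorem \ref{thm:main}]
Apply Theorem \ref{thm:generic} with $\mathcal X=\mathcal A_\delta$. The positive functions form a nonempty open subset of $\mathcal A_\delta$, so some positive $\gamma$ satisfies (\ref{eq:osc}) for all $k$. Every element of $\mathcal A_\delta$ is real analytic.
\end{proof}

\end{document}
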